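\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\J}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Sol}{\mathcal S}
\newcommand{\ee}{\mathsf e}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nb}[theo]{Remark}
\numberwithin{equation}{section}

\title[Self-similar blow-up for the 3-D wave kinetic equation]{Three dimensional wave kinetic equation: self-similar profile and finite time blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

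\begin{abstract}
We prove two results on the isotropic wave kinetic equation of the three dimensional cubic Schr\"odinger equation. (1) It has a self-similar blow-up solution of the second kind, whose profile is positive, bounded, and decays like $\omega^{-\nu}$ for some $\nu\in(1,3/2)$. Such a solution was predicted by Svistunov in 1991 as the precursor of Bose--Einstein condensation, and had only been observed numerically. (2) There are compactly supported initial data whose solutions blow up with this profile. The profile is obtained by a continuation argument in a class of log-convex functions. The proof uses no small parameter and no computer assistance.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the formation of singularities in the isotropic four-wave kinetic equation
\begin{equation}\label{eq:1}
\partial_tf(t,\omega)=\Q(f)(t,\omega),\qquad\omega\ge0,
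\end{equation}
whose collision operator is
\begin{equation}\label{eq:Q}
\Q(f)(\omega_1)=\iint W\,\big[f_3f_4(f_1+f_2)-f_1f_2(f_3+f_4)\big]\dd\omega_3\dd\omega_4,\qquad W=\frac{\min_{i}\sqrt{\omega_i}}{\sqrt{\omega_1}}.
\end{equation}
Here $f_i=f(\omega_i)$, $\omega_2=\omega_3+\omega_4-\omega_1$, and all four frequencies are positive. The equation governs the spectrum of weakly nonlinear random solutions of the cubic Schr\"odinger equation in dimension three \cite{DH}, with $\omega=|k|^2$. It is also the large occupation limit of the Nordheim equation for bosons. The conserved quantities are the mass $\int\omega^{1/2}f$ and the energy $\int\omega^{3/2}f$.

Svistunov \cite{Sv} predicted that Bose--Einstein condensation is preceded by a self-similar blow-up of \eqref{eq:1} at $\omega=0$, which leaves behind a power law $\omega^{-\nu}$. Simulations support this picture. They give $\nu\approx1.24$ in \cite{ST}, $\nu\approx1.234$ in \cite{LLPR} and $\nu\approx1.22$ in \cite{SGMN}.

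On the rigorous side, Escobedo and Vel\'azquez \cite{EV1,EV2} proved that blow-up and condensation occur in finite time; see also \cite{Lu}, and \cite{LL} for other kernels. Estimates near the blow-up time are given in \cite{BV} for the Nordheim equation. None of these works produces a blow-up profile. The self-similar solutions of \cite{KV} solve a different, quadratic equation, and describe large times. The lack of an existence proof for Svistunov's solution is pointed out in \cite{SGMN}, and its existence is a hypothesis of the recent formal study \cite{EV3}. Our purpose is to supply this proof.

The rest of this introduction sets up the problem and states the results. Section \ref{sec:est} collects estimates on $\Q$. In Section \ref{sec:touch} we prove two inequalities which keep a profile from losing its shape along a deformation. Section \ref{sec:RJ} rules out profiles with a tail of order $1/\omega$, and Section \ref{sec:exi} contains the proofs of the main theorems. We close with some open problems. Two computations are deferred to the Appendix.

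\subsection{Self-similar equation and the blow-up asymptotic}
For $\nu>1$, the function
\begin{equation}\label{eq:ansatz}
f(t,\omega)=(T-t)^{-\nu\mu}F\Big(\frac{\omega}{(T-t)^{\mu}}\Big),\qquad\mu=\frac1{2(\nu-1)},
\end{equation}
solves \eqref{eq:1} if and only if
\begin{equation}\label{eq:profile}
\mu\,(\omega F'+\nu F)=\Q(F).
\end{equation}
No conservation law fixes $\nu$, which is therefore a nonlinear eigenvalue. We answer the following questions.
\begin{enumerate}[\textbf{Question} 1.]
\item Is there an exponent $\nu$ for which \eqref{eq:profile} has a positive solution that is bounded at the origin and behaves like $\omega^{-\nu}$ at infinity?
\item Does this profile describe the blow-up of some solution of \eqref{eq:1} with finite mass and energy?
\end{enumerate}
For second order diffusion models such eigenvalue problems can be treated in a phase plane \cite{AG,GN}. This is not possible for an integral operator. We use instead the following form of the homotopy invariance of the Leray--Schauder degree \cite{LS}.

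\begin{theo}[\textbf{Continuation principle}]\label{theo:LS}
Let $\mathcal B$ be a Banach space, and let $\mathcal F$ be a continuous, locally compact map from a relatively open subset of $\mathcal B\times[0,\infty)$ to $\mathcal B$. Let $\Sol$ be a compact and relatively open subset of $\{(x,\alpha):x=\mathcal F(x,\alpha)\}$. Then the fixed point index of $\mathcal F(\cdot,0)$ at the set $\{x:(x,0)\in\Sol\}$ is zero.
\end{theo}

\subsection{Notations}
We write $D=\omega\partial_\omega$, whatever the name of the variable, and $\lesssim$ for inequality up to a constant. Given $f$, we set
\begin{gather*}
M(R)=\int_0^R\sqrt\omega f\dd\omega,\qquad E(R)=\int_0^R\omega^{3/2}f\dd\omega,\\
m(R)=\int_0^R(R-\omega)\sqrt\omega f\dd\omega,\qquad K(R)=\int_0^R(R-\omega)\sqrt\omega\,\Q(f)\dd\omega,
\end{gather*}
so that $m'=M$ and $(D-1)m=E$. For $f>0$ we define
\[
\kappa=-\frac{f'}f,\qquad c=\frac{Dm}m=1+\frac Em .
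\]
We call $c$ the \emph{local exponent} of $f$. If $f$ is continuous and positive at $0$, then $c(0+)=5/2$. For $p(\omega):=1/\omega$ one has $c\equiv3/2$. Finally, for $0\le l\le\omega$,
\begin{gather*}
A(l,\omega)=\int_0^\infty f(l+v)f(\omega+v)\dd v,\qquad C(l,\omega)=\int_l^\omega f(y)f(l+\omega-y)\dd y,\\
B=C+2A,\qquad H(l,\omega)=\int_l^\omega f,\qquad\Gamma(\omega)=\iint_{x,y>\omega}f(x)f(y)f(x+y-\omega)\dd x\dd y .
\end{gather*}

\subsection{Collision operator and admissible functions}
Let $f$ be bounded and integrable, so that each term of \eqref{eq:Q} converges absolutely. We split the integral according to which frequency is the smallest. If it is $\omega_1$, the terms containing $f_1$ cancel after integration and $\Gamma$ remains. Otherwise we call the smallest frequency $l$. This gives
\begin{equation}\label{eq:dec}
\begin{gathered}
\Q(f)(\omega)=\Gamma(\omega)+\frac1{\sqrt\omega}\int_0^\omega\sqrt l\,\NN(l,\omega)\dd l,\\
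\NN=2\big(f(l)-f(\omega)\big)A+\big(f(l)+f(\omega)\big)C-4f(l)f(\omega)H .
\end{gathered}
\end{equation}
Equivalently $\Q(f)=\Q^+(f)-f\LL(f)$, where $\Q^+(f)=\iint Wf_2f_3f_4$ and
\begin{equation}\label{eq:loss}
\LL(f)(\omega)=\frac2{\sqrt\omega}\iint_{y<z}f(y)f(z)\,w\dd y\dd z,\qquad
w=\begin{cases}2\sqrt y-\sqrt{(y+z-\omega)_+},&z<\omega,\\ \sqrt{(\omega+y-z)_+},&z>\omega.\end{cases}
\end{equation}
Both $\Q^+$ and $\LL$ have nonnegative kernels.

\begin{nb}\label{nb:RJ}
By Lemma \ref{lem:weights} below, \eqref{eq:dec} makes sense whenever $|f|\lesssim1/\omega$. We take it as the definition of $\Q$ for such functions, which occur as limits of integrable ones. For $f=p$ a direct computation gives $\NN=0$, hence
\[
\Q(p)=\Lambda_0\,p,\qquad\Lambda_0:=\Gamma(1)>0 .
\]
Thus the Rayleigh--Jeans spectrum $p$ is not stationary for the extended operator, although the integrand of \eqref{eq:Q} vanishes on it. The functions in our main theorems are integrable, and for them the two definitions agree.
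\end{nb}

\begin{defi}\label{defi:adm}
A function $f\in\mathcal C^1([0,\infty))\cap\mathcal C^2((0,\infty))$ is \emph{admissible} if it is positive and log-convex, if $f\lesssim(1+\omega)^{-1}$, and if $\min(c,2)$ is nonincreasing.
\end{defi}

For an admissible function $\kappa$ is positive and nonincreasing, and $|Df|\lesssim(1+\omega)^{-1}$ by convexity.

\subsection{Strategy and main results}
Our main theorem answers \textbf{Question 1}.

\begin{theo}\label{theo:main}
There exist $\nu\in(1,\frac32)$ and a positive, decreasing, log-convex function $F\in\mathcal C^1([0,\infty))\cap\mathcal C^\infty((0,\infty))$ which solves \eqref{eq:profile} and satisfies
\[
\lim_{\omega\to\infty}\omega^\nu F(\omega)=F_\infty\in(0,\infty).
\]
In particular, \eqref{eq:ansatz} is a solution of \eqref{eq:1} which is bounded for each $t<T$ and tends to $F_\infty\omega^{-\nu}$ as $t\to T$.
\end{theo}

This solution has infinite mass. The answer to \textbf{Question 2} is the following.

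\begin{theo}\label{theo:finite}
Let $F$ and $\nu$ be as above, and let $1<s<\min(\nu,\frac98)$. There exist $\varepsilon>0$ and a nonnegative, continuous, compactly supported initial datum for which \eqref{eq:1} has a nonnegative solution on $[0,1)$, conserving mass and energy, such that
\[
\sup_{\xi\ge0}\,(1+\xi)^s\Big|(1-t)^{\nu\mu}f\big(t,(1-t)^\mu\xi\big)-F(\xi)\Big|\lesssim(1-t)^\varepsilon .
\]
\end{theo}

To prove Theorem \ref{theo:main} we deform the profile equation into
\begin{equation}\label{eq:hom}
DF+\nu F+\beta\omega\big(DF+\tfrac72F\big)=\alpha\,\Q(F),\qquad\alpha\ge0,\quad\beta>0,
\end{equation}
which is explicitly solvable for $\alpha=0$. We then follow its solutions until $\beta\to0$.

The danger comes from Remark \ref{nb:RJ}: a multiple of $1/\omega$ solves \eqref{eq:profile} for every $\nu>1$. Along the deformation, $\omega F$ could stay close to a positive constant, or oscillate around it, over longer and longer ranges of $\log\omega$. The limit would then be unbounded at the origin or would have the wrong tail.

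Admissibility forbids oscillations, since the local exponent crosses the level $3/2$ only once. Propositions \ref{prop:log} and \ref{prop:touch} show that an admissible solution of \eqref{eq:hom} is strictly admissible, so that this property persists. The scheme is modelled on the continuity method for convexity in elliptic problems \cite{CF}. A monotone approach to $1/\omega$ is excluded separately in Proposition \ref{prop:RJ}.

\section{Estimates on the collision operator}\label{sec:est}

\subsection{Weighted bounds}

\begin{lem}\label{lem:weights}
Let $0\le\delta\le\frac18$ and $s\ge1$. If $|f|\le a(1+\omega)^{-1-\delta}$ and $|f|\le a'(1+\omega)^{-s}$, then
\[
|\Q^+(f)|\lesssim a^2a'(1+\omega)^{-s-2\delta},\qquad|\LL(f)|\lesssim a^2(1+\omega)^{-2\delta}.
\]
The same holds with $\omega$ in place of $1+\omega$ throughout.
\end{lem}

\begin{proof}
By symmetry we may restrict $\Q^+$ to $\omega_3\le\omega_4$, where $2\omega_4\ge\omega_1+\omega_2$. We use the second bound for $f_4$ and the first for $f_2,f_3$.

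For homogeneous weights, scaling reduces the claim to $\omega_1=1$. There $W\le\min(1,\omega_2)^{1/4}\min(1,\omega_3)^{1/4}$ and $\omega_4^{-s}\lesssim(1+\omega_2)^{-1/2}(1+\omega_3)^{-1/2}$. The integral is therefore bounded by a multiple of the square of
\[
\int_0^\infty\min(1,y)^{1/4}y^{-1-\delta}(1+y)^{-1/2}\dd y<\infty .
\]
For $\LL$ we use $w\le2\sqrt{\min(y,\omega)}\,\mathbf 1_{z<y+\omega}$.

This also proves the first statement for $\omega\ge1$. For $\omega\le1$, the two integrals are bounded by multiples of $\iint(1+\omega_2)^{-3/2}(1+\omega_3)^{-3/2}$ and $\iint_{|y-z|<1}(1+y)^{-1}(1+z)^{-1}$.
\end{proof}

As the kernels are nonnegative, the same bounds hold for the associated multilinear forms. Moreover $\Q(f_n)\to\Q(f)$ pointwise on $(0,\infty)$ if $f_n\to f$ pointwise with $|f_n|\lesssim1/\omega$. Let $\Q'(f)$ denote the differential of $\Q$ at $f$. Homogeneity gives
\begin{equation}\label{eq:scal}
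\Q'(f)[f]=3\Q(f),\qquad\Q'(f)[Df]=(D-2)\Q(f).
\end{equation}
Iterating, $D^k\Q(f)$ is a sum of trilinear terms in $f,\dots,D^kf$.

Let $\X$ be the Banach space of functions $f\in\mathcal C^2([0,\infty))$ with
\[
\|f\|_\X=\sum_{k\le2}\sup_\omega\,(1+\omega)^{3+k}|f^{(k)}(\omega)|<\infty .
\]

\begin{lem}\label{lem:origin}
The operator $\Q$ is a continuous cubic map from $\X$ to $\X$. For $f\in\X$ and $\omega\le1$ one has $|\Q(f)''(\omega)-\Q(f)''(0)|\lesssim\omega\|f\|_\X^3$, and
\begin{equation}\label{eq:zero}
\Q(f)'(0)=\Gamma'(0),\qquad\Q(f)''(0)=\Gamma''(0)-\tfrac{16}{15}\big(f'(0)A(0,0)+f(0)^3\big).
\end{equation}
If in addition $f$ is convex and $|f|+|f'|\le a/(1+\omega)$, then $|\Q(f)''(\omega)|\lesssim1+\omega\sup_{[0,1]}f''$ for $\omega\le1$, with a constant depending only on $a$.
\end{lem}

\begin{proof}
For $\omega\ge1$ use \eqref{eq:scal} and Lemma \ref{lem:weights}. For $\omega\le1$ write $\Q(f)=\Gamma+\omega P$ with $P=\int_0^1\sqrt\theta\,\NN(\theta\omega,\omega)\dd\theta$. We have
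\begin{align*}
\Gamma'&=-2fA(\omega,\omega)-\int_\omega^\infty f'(z)C(\omega,z)\dd z,\\
\Gamma''&=-2f'A(\omega,\omega)+f^3+\int_\omega^\infty f''(z)C(\omega,z)\dd z,
\end{align*}
so $\Gamma''$ is Lipschitz. After rescaling the integrals $C$ and $H$ to a fixed interval, we see that $P$ is $\mathcal C^2$ and that $P'$ involves only $f$ and $f'$. The bounds follow from $\Q(f)''=\Gamma''+2P'+\omega P''$, using $\int|f''|=|f'(0)|$ in the convex case. Finally, on $l=\omega$ we have $\NN=0$ and $\partial_\omega\NN=-2f'A-2f^3$. Since $\int_0^1\sqrt\theta(1-\theta)\dd\theta=\frac4{15}$, this gives \eqref{eq:zero}.
\end{proof}

\subsection{Weak form and linearization}
The usual weak form is
\[
\int\varphi\sqrt\omega\,\Q(f)\dd\omega=\iiint\min_i\sqrt{\omega_i}\;f_1f_2f_3\,(\varphi_3+\varphi_4-\varphi_1-\varphi_2)\dd\omega_1\dd\omega_2\dd\omega_3 .
\]
Following \cite{EV1,EV2}, we symmetrize it in $\omega_1,\omega_2,\omega_3$. For $\varphi=(R-\cdot)_+$ and $l=x+y-z$ this yields
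\begin{multline}\label{eq:K}
K(R)=2\iiint_{x<y<z}f(x)f(y)f(z)\Big[\sqrt x\,\big(y-x-|z-R|\big)_+\\
+\sqrt{l_+}\,\min(R-l,\,x-l,\,z-R)_+\Big]\dd x\dd y\dd z .
\end{multline}
The kernel is nonnegative, and the formula extends to $|f|\lesssim1/\omega$ by truncation.

Since $\min_i\sqrt{\omega_i}\le(\omega_1\omega_2\omega_3)^{1/6}$, the choice $\varphi=1$ is allowed when $|f|\lesssim(1+\omega)^{-3/2}$. It gives $\int\sqrt\omega\,\Q(f)=0$. Hence
\begin{equation}\label{eq:mass}
K(R)=o(R)\quad\text{as }R\to\infty,\qquad\text{if }|f|\lesssim(1+\omega)^{-3/2}.
\end{equation}

Differentiating \eqref{eq:dec} with respect to $f$, we find
\[
\Q'(f)[\phi](\omega)=-\LL(f)(\omega)\phi(\omega)+\int_0^\infty\J(\omega,S)\phi(S)\dd S .
\]
For $S>\omega$, with $u=\omega-z$, the kernel is
\begin{equation}\label{eq:Jright}
\J(\omega,S)=B(\omega,S)+\frac2{\sqrt\omega}\int_0^\omega\sqrt z\,\big(f(z)-f(\omega)\big)\big(f(S+u)+f(S-u)\big)\dd z .
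\end{equation}
For $S<\omega$, with $u=S-z$, it is given by
\begin{multline}\label{eq:Jleft}
\sqrt\omega\,\J(\omega,S)=\sqrt S\,\big(B(S,\omega)-4f(\omega)H(S,\omega)\big)\\
+2\int_0^S\sqrt z\,f(z)\big(f(\omega+u)+f(\omega-u)-2f(\omega)\big)\dd z\\
+2\int_0^S\sqrt z\,f(\omega)\big(f(\omega-u)-f(\omega+u)\big)\dd z .
\end{multline}
If $f$ decreases to $0$, then
\begin{multline}\label{eq:Bdec}
\partial_\omega B(l,\omega)=f\big(\tfrac{l+\omega}2\big)^2-2\int_0^{(\omega-l)/2}f(l+u)|f'(\omega-u)|\dd u\\
-2\int_0^\infty f(l+u)|f'(\omega+u)|\dd u\le0,
\end{multline}
because $f(l+u)\ge f(\omega\mp u)$ in the respective integrals.

\section{Inequalities at a degenerate point}\label{sec:touch}

\subsection{Log-convexity}

\begin{prop}\label{prop:log}
Let $f\in\X$ be positive and log-convex, and suppose that $\kappa'(R)=0$ for some $R\ge0$. Set $\sigma=R\kappa(R)$. Then, at the point $R$,
\[
\Big(\frac{\Q(f)}f\Big)''>0\quad\text{if }\sigma\le1,\qquad\Big(\frac{\Q(f)}f\Big)''+\frac1R\Big(\frac{\Q(f)}f\Big)'>0\quad\text{if }\sigma>1 .
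\]
\end{prop}

\begin{proof}
Suppose first that $R>0$. By scaling we take $R=f(1)=1$. Let $\iota=0$ if $\sigma\le1$, and $\iota=1$ otherwise. With $\ee(\omega)=e^{\sigma(1-\omega)}$, write
\[
f=\ee\,(1+r_-+r_+),\qquad\rho=\ee\,r_-,\qquad r=1+r_+,
\]
where $r_-$ is supported in $[0,1]$ and $r_+$ in $[1,\infty)$. Both are nonnegative, convex and $\mathcal C^2$, and $r$ is log-convex and nondecreasing.

We shall bound $(\partial^2+\iota\partial)(\Q(f)/\ee)(1)$ from below by a positive number depending only on $\sigma$. By continuity in $\X$ we may replace $r_-$ by $r_-(\cdot+\varepsilon)$. We then compute for $1-\varepsilon<\omega\le1$, where $f=\ee$.

\smallskip
\emph{The term $\Gamma$.} From $\Gamma(\omega)=\int_\omega^\infty f(z)C(\omega,z)\dd z$ we get
\[
\frac\Gamma\ee(\omega)=\frac{\ee(\omega)^2}{4\sigma^2}+\int_1^\infty\ee(z)^2\Big[r_+(z)(z-\omega)+r(z)\Big(2\int_1^zr_++(r_+*r_+)(z+\omega)\Big)\Big]\dd z .
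\]
The function $r_+*r_+$ is convex and nondecreasing. With $X_*=\int_1^\infty\ee^2(r^2-1)\ge0$, it follows that
\begin{equation}\label{eq:Gam}
(\Gamma/\ee)''(1)\ge1,\qquad(\Gamma/\ee)'(1)\ge-\frac1{2\sigma}-\frac{X_*}2 .
\end{equation}

\emph{The term $\NN$.} For a function $Z$ of $\omega$, put
\[
\DD Z=(\partial^2+\iota\partial)(\omega^{-1/2}Z)(1)=\big[Z''-(1-\iota)Z'+(\tfrac34-\tfrac\iota2)Z\big](1).
\]
The second term of \eqref{eq:dec} contributes
\begin{equation}\label{eq:Ncontr}
\partial_\omega\NN(1,1)+\int_0^1\sqrt l\,\DD(\NN/\ee)\dd l,\qquad\partial_\omega\NN(1,1)=2\sigma X_*-1 .
\end{equation}
Let $x=\sigma(\omega-l)$ and $y(\omega)=f(l)-\ee(\omega)\ge0$. Expanding $A$, $C$ and $H$ gives
\begin{multline}\label{eq:Nexp}
\frac\NN\ee=2y\big(\ee(l)X_l+\tilde X_l\big)+\frac{\ee(l)\rho(l)}\sigma\,\phi_1(x)+\frac{\ee(l)^2}\sigma\,\phi_2(x)\\
+4\int\rho(l+v)\big[f(l)(\cosh\sigma v-1)+\ee(\omega)\sinh\sigma v\big]\dd v\\
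+\big(f(l)+\ee(\omega)\big)\ee(l)\int r_-(l+v)r_-(\omega-v)\dd v .
\end{multline}
Here the integrals are over $v>0$, and
\begin{gather*}
\phi_1=x-3+4e^{-x},\qquad\phi_2=x-3+(x+3)e^{-x},\\
X_l(\omega)=\int e^{-2\sigma v}\big(r(l+v)r(\omega+v)-1\big)\dd v,\qquad\tilde X_l(\omega)=\int\rho(l+v)e^{-\sigma v}r_+(\omega+v)\dd v .
\end{gather*}
The last two lines of \eqref{eq:Nexp} are nonnegative, nonincreasing and convex in $\omega$, so $\DD$ is nonnegative on them. For the first term we use, at $\omega=1$,
\[
\DD(yZ)=y\,\DD Z+\sigma\big(2Z'-(\sigma+1-\iota)Z\big).
\]

The weight $\rho(l+v)e^{-\sigma v}$ is supported in $[0,1]$, and it is still nonincreasing after multiplication by $e^{2\sigma v}$. Therefore $\tilde X_l\le\tilde X_l'\le\tilde X_l''$ and $\tilde X_l'\ge2\sigma\tilde X_l$. Hence $\DD(y\tilde X_l)\ge0$.

The weight $k_0(v)=e^{-2\sigma v}r(l+v)$ is log-convex, and so are $k_1=\int_v^\infty k_0$ and $k_2=\int_v^\infty k_1$. Thus $k_1^2\le k_0k_2$. The integrals of $k_0,k_1,k_2$ against $r_+''(1+v)$ are respectively $X_l''$, $X_l'$, and at most $X_l$. By the Cauchy--Schwarz inequality $(X_l')^2\le X_lX_l''$, whence $\DD X_l\ge0$. Since $r'/r$ is nondecreasing,
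\[
X_l'\ge\frac12\int e^{-2\sigma v}\partial_v\big(r(l+v)r(1+v)\big)\dd v=\sigma X_l .
\]
Using $0\le X_l\le X_*$ and $(1-\sigma)e^\sigma\le1$, we conclude that
\[
\int_0^1\sqrt l\;2\ee(l)\,\DD(yX_l)\dd l\ge-\tfrac43(1-\iota)\sigma X_* .
\]
The term $2\sigma X_*$ in \eqref{eq:Ncontr} absorbs both this loss and the loss $\iota X_*/2$ from \eqref{eq:Gam}.

The exponential series gives $(3-x)e^x\le3+2x+\frac12x^2\le4+4x^2$, that is, $\phi_1\ge-4x^2e^{-x}$. Since $x\le\sigma$ and $\phi_1'\le0$ on $[0,1]$, we get $\DD\phi_1\ge4x^2e^{-x}+\min(\phi_1,0)\ge0$. Collecting all terms,
\[
(\partial^2+\iota\partial)\frac{\Q(f)}\ee(1)\ge-\frac\iota{2\sigma}+\frac1\sigma\int_0^1\sqrt l\,e^{2x}\Big[\sigma^2\phi_2''-(1-\iota)\sigma\phi_2'+(\tfrac34-\tfrac\iota2)\phi_2\Big]\dd l,
\]
where now $x=\sigma(1-l)$ and $\phi_2''=(1+x)e^{-x}$.

If $\iota=0$, we use $\phi_2\ge-x\ge-\sigma$. The bracket is then at least
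\[
\sigma\big((x^2+2x+2)e^{-x}-\tfrac74\big)\ge\sigma\big(\tfrac5e-\tfrac74\big)>0 .
\]
If $\iota=1$, we use $\phi_2\ge-2(1+x)e^{-x}$. This is clear for $x\ge3$, and follows from $e^x\phi_2\ge-x-\frac12x^2$ for $x\le3$. The bracket is then at least $\frac12(1+x)e^{-x}$. Since $(1+x)e^x\ge1+2(1-l)$, the right-hand side is at least $\frac1{2\sigma}(\frac65-1)>0$.

\smallskip
It remains to treat $R=0$. Take $f(0)=1$ and $\ee=e^{-\kappa(0)\omega}$. The value of $(\Gamma/\ee)''$ at a point depends only on $f$ to the right of that point and is translation invariant, so \eqref{eq:Gam} gives $(\Gamma/\ee)''(0)\ge1$. Moreover $\kappa(0)A(0,0)\ge\frac12$. By \eqref{eq:zero}, $(\Q(f)/f)''(0)\ge\frac7{15}$.
\end{proof}

\subsection{Monotonicity of the local exponent}

\begin{prop}\label{prop:touch}
Let $f$ be admissible, and let $R>0$ be such that $c_0:=c(R)\le2$ and $Dc(R)=0$. Set $\gamma=3c_0-3$. Let $\lambda=1$ if $c_0\le\frac32$, and $\lambda=c_0$ if $c_0>\frac32$. Then
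\[
(D-\lambda)(D-\gamma)K(R)<0 .
\]
\end{prop}

The proof separates the frequencies below $R$ from those above $R$. We take $R=1$ and, for an affine function $\ell$, we write
\begin{equation}\label{eq:split}
\int_0^1\ell\sqrt\omega\,\Q'(f)[\phi]\dd\omega=\int_0^1\psi(S)\sqrt S\,\phi(S)\dd S+\int_1^\infty U(S)\phi(S)\dd S,
\end{equation}
where
\[
U(S)=\int_0^1\ell\sqrt\omega\,\J(\omega,S)\dd\omega,\qquad\psi(S)=S^{-1/2}U(S)-\ell(S)\LL(f)(S).
\]

\begin{lem}\label{lem:left}
Let $f\in\mathcal C^1((0,\infty))$ be convex, with $0\le f\lesssim1/\omega$. Let $\ell(\omega)=\ell_0+\lambda(\omega-1)$ with $\lambda\ge1$. Assume either that $\ell_0=0$, or that $\ell_0=1$ and $|f'(1)|<3f(1)$. Then $\psi''(S)\le-\lambda B(S,1)$ on $(0,1)$, in the sense of distributions.
\end{lem}

\begin{proof}
By approximation and Lemma \ref{lem:weights}, we may assume that $f$ is smooth on $[0,\infty)$ with compact support. Conservation of mass and energy gives $-\psi(S)=S^{-1/2}\int_1^\infty\ell\sqrt\omega\,\J(\omega,S)\dd\omega$. Write this as $\psi_1+\psi_2+\psi_3$, according to the three lines of \eqref{eq:Jleft}.

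With $\varphi=\ell\,\mathbf 1_{(1,\infty)}$ we have
\[
\psi_1(S)=2\iint_{S<y<z}f(y)f(z)\big[\varphi(z+y-S)+\varphi(z-y+S)-2\varphi(z)\big]\dd y\dd z .
\]
For smooth $\varphi$ the bracket vanishes to second order at $y=S$, so that $\psi_1''=\int\varphi''(\omega)B(S,\omega)\dd\omega$. By mollification and \eqref{eq:Bdec},
\[
\psi_1''=\lambda B(S,1)-\ell_0\,\partial_\omega B(S,1)\ge\lambda B(S,1).
\]

Next, $\psi_2=2S^{-1/2}\int_0^S\sqrt zf(z)\,\mathfrak a(S-z)\dd z$, where $\mathfrak a(0)=\mathfrak a'(0)=0$ and
\[
\mathfrak a''(u)=\sum_\pm\big(\lambda f+\ell_0|f'|\big)(1\pm u).
\]
For $u\le y<1$, convexity gives $2f(1)\le\sum_\pm f(1\pm u)\le\sum_\pm f(1\pm y)$ and $\sum_\pm|f'(1\pm u)|\le|f'(1)|+|f'(1-y)|$. Hence
\[
\mathfrak a''(u)\le\mathfrak a''(y)+\ell_0|f'(1)|\le\tfrac85\,\mathfrak a''(y),
\]
the last step because $\mathfrak a''(y)\ge2f(1)+\ell_0|f'(1)|\ge\frac53\ell_0|f'(1)|$. With $y=S-z$ we obtain
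\begin{align*}
S^{5/2}\partial_S^2\big(S^{-1/2}\mathfrak a(S-z)\big)&=S^2\mathfrak a''(y)-\int_0^y\mathfrak a''(u)\big(S-\tfrac34(y-u)\big)\dd u\\
&\ge\mathfrak a''(y)(S-y)(S-\tfrac35y)\ge0 .
\end{align*}
So $\psi_2$ is convex.

Finally, $\psi_3=2S\int_0^1\sqrt\theta\,\mathfrak b(S(1-\theta))\dd\theta$ with $\mathfrak b(u)=\int_1^\infty\ell f(\omega)\big(f(\omega-u)-f(\omega+u)\big)\dd\omega$. It suffices to show that $u\,\mathfrak b(u)$ is convex. On the one hand,
\[
2\mathfrak b'(u)\ge2\int_1^\infty\ell f|f'|=\ell_0f(1)^2+\lambda\int_1^\infty f^2 .
\]
On the other hand, an integration by parts and the bound $u|f'(\omega+u)|\le f(\omega)$ give
\[
-u\,\mathfrak b''(u)\le u\int_1^\infty\ell f(\omega)f''(\omega+u)\dd\omega\le\ell_0f(1)^2+\lambda\int_1^\infty f^2 .
\]
Thus $(u\,\mathfrak b)''\ge0$.
\end{proof}

The next two lemmas are proved in Appendix \ref{app}. In both, $f$ is admissible, $f(1)=1$, $c(1)=c_0$, $Dc(1)=0$ and $\ell=1+c_0(\omega-1)$.

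\begin{lem}\label{lem:right}
If $\frac32<c_0<2$ and $\kappa(1)=\frac52-c_0$, then $S^{-3/2}U(S)$ is nonincreasing on $(1,\infty)$.
\end{lem}

\begin{lem}\label{lem:two}
If $c_0=2$ and $\kappa(1)\le\frac12$, then $\int_1^\infty U\,(D+\frac12)f\dd S<0$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:touch}]
Take $R=f(1)=1$ and $\sigma=\frac52-c_0$. By admissibility $c\ge c_0$ on $(0,1)$ and $D^2c(1)\ge0$. If $c_0<2$, then $c$ is nonincreasing near $1$ and on $[1,\infty)$, and $D^2c(1)=0$. From $\omega^{5/2}f=m(c^2-c+Dc)$ we get
\[
\kappa(1)=\sigma-\frac{D^2c(1)}{c_0^2-c_0}\le\sigma<\frac32,
\]
with $\kappa(1)=\sigma$ when $c_0<2$.

Let $\phi=(D+\sigma)f$ and $\ell=1+\lambda(\omega-1)$. By \eqref{eq:scal}, $\Q'(f)[\phi]=(D+3\sigma-2)\Q(f)$. Integrating twice against $\sqrt\omega\dd\omega$ gives $(D-\gamma)K$. So the left-hand side of \eqref{eq:split} equals $(D-\lambda)(D-\gamma)K(1)$. In the same way
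\[
\sqrt S\,\phi=n'',\qquad n:=(D-c_0)m=(c-c_0)m,\qquad n(1)=n'(1)=0 .
\]

On $(0,1)$ the function $n$ is nonnegative. It is positive near $0$, where it is $O(S^{5/2})$. The function $\psi$ is bounded by \eqref{eq:Jright}--\eqref{eq:Jleft}, and concave by Lemma \ref{lem:left}. Two integrations by parts give
\[
\int_0^1\psi\,n''\dd S\le-\lambda\int_0^1B(S,1)\,n(S)\dd S<0 .
\]

It remains to see that $\int_1^\infty U\phi\le0$. For $c_0=2$ this is Lemma \ref{lem:two}. For $c_0<2$, the function $S^{-3/2}U$ is nonincreasing. This is Lemma \ref{lem:right} if $c_0>\frac32$. If $c_0\le\frac32$, then $\ell=\omega\ge0$ and it follows from \eqref{eq:Jright} and \eqref{eq:Bdec}.

Now $n/S=(c-c_0)\,m/S$ is nonincreasing on $[1,\infty)$, because $m/S$ increases while $c-c_0$ is nonpositive and nonincreasing. Thus $(D-1)n\le0$ there. Since $((D-1)n)'=S^{3/2}\phi$, $|(D-1)n|\lesssim S^{3/2}$ and $U(S)\to0$, we conclude that
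\[
\int_1^\infty U\phi\dd S=-\int_1^\infty\big(S^{-3/2}U\big)'\,(D-1)n\dd S\le0 .\qedhere
\]
\end{proof}

\section{Exclusion of Rayleigh--Jeans tails}\label{sec:RJ}

\subsection{Linearization at the Rayleigh--Jeans spectrum}
In this section $x=\log\omega$. By scale invariance, the linearization at $p$ is a convolution operator:
\[
\omega\,\Q'(p)[p\,v]=\int_\R J(y)v(x+y)\dd y-\LL_*v(x),\qquad J(y)=\J(1,e^y),\quad\LL_*=\LL(p).
\]
The test function below is built as in the theory of spreading speeds \cite{We}.

\begin{lem}\label{lem:test}
There is a nonnegative $\zeta\in\mathcal C^3_c(\R)$ such that
\[
Z_*:=\Lambda_0^{-1}\big(J*\zeta-\LL_*\zeta\big)-\zeta+2\zeta'>0\quad\text{on }\R .
\]
\end{lem}

\begin{proof}
For $f=p$, the coefficient of a variation of $f_2$ in \eqref{eq:Q} is $-\omega_2p_1p_3p_4$, and that of a variation of $f_3$ is $\omega_3p_1p_2p_4$. Accordingly \eqref{eq:Jright}--\eqref{eq:Jleft} reduce to $\J(\omega,S)=S\omega^{-3/2}G(\omega,S)$, where
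\[
G(\omega,S)=2\int_0^\infty\frac{\sqrt{\min(z,\omega,S)}}{z(z+|\omega-S|)}\dd z-2\int_0^{(\omega+S)/2}\frac{\sqrt{\min(z,\omega,S)}}{z(\omega+S-z)}\dd z .
\]
This kernel is symmetric and homogeneous of degree $-\frac12$. It is positive for $S>\omega$ by \eqref{eq:Jright}, hence everywhere. So $J>0$, and
\[
\Lambda(\theta):=\int_\R J(y)e^{-\theta y}\dd y-\LL_*=\int_0^\infty G(1,S)S^{-\theta}\dd S-\LL_*\in(-\infty,\infty]
\]
is convex, with $\Lambda(\theta)=\Lambda(\frac32-\theta)$.

By \eqref{eq:scal}, $\Lambda(0)=3\Lambda_0$. For $\theta=1$ the two terms of $G$ contribute $2\Q^+(p)(1)$ and $-\Q^+(p)(1)$. Hence $\Lambda(\frac12)=\Lambda(1)=\Lambda_0$. By convexity, $\Lambda\ge(3-4\theta)\Lambda_0$ outside $(0,\frac12)$, and $\Lambda\ge\Lambda_0$ outside $(\frac12,1)$. Therefore
\[
h(\theta):=\Lambda(\theta)/\Lambda_0-1+2\theta>0\qquad\forall\,\theta\in\R .
\]

Define $h_N$ in the same way, with $J_N=(1-\frac1N)J\mathbf 1_{[-N,N]}$ in place of $J$. For $N\ge2$ the sets $\{h_N\le0\}$ are compact, nested, and have empty intersection. So we can fix $N$ with $\min h_N>0$. Let $\theta$ be the minimizer. Put $\chi(x)=(1-x^2/L^2)_+^4$ and $\zeta=e^{\theta x}\chi$. Since $h_N'(\theta)=0$,
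\begin{multline*}
e^{-\theta x}\big(Z_*-\Lambda_0^{-1}(J-J_N)*\zeta\big)\\
=h_N(\theta)\chi(x)+\frac1{\Lambda_0}\int J_N(y)e^{-\theta y}\big[\chi(x-y)-\chi(x)+y\chi'(x)\big]\dd y .
\end{multline*}
Let $L\ge4N$. For $|x|\ge3L/4$ the bracket is nonnegative, since $\chi$ is convex on each component of $\{|x|\ge L/2\}$. For $|x|\le3L/4$ it is $O(L^{-2})$, while $\chi$ is bounded below. So the right-hand side is nonnegative for large $L$. As $(J-J_N)*\zeta>0$, the lemma follows.
\end{proof}

\subsection{A Liouville property}
Integrating \eqref{eq:hom} twice against $\sqrt\omega\dd\omega$, and using $(RE)''=R^{3/2}(DF+\frac72F)$, we obtain
\begin{equation}\label{eq:int}
\alpha K=(1+\beta R)E-(\tfrac32-\nu)m .
\end{equation}
This identity is the reason for the coefficient $\frac72$ in \eqref{eq:hom}.

\begin{prop}\label{prop:RJ}
Let $F$ be an admissible solution of $DF+\nu F=\alpha\Q(F)$, with $\alpha>0$ and $\nu\le\frac32$. Then $c(R)<\frac32$ for some $R$.
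\end{prop}

\begin{proof}
Suppose that $c\ge\frac32$ everywhere, and let $m_p=\frac43R^{3/2}$. Then $m/m_p$ is nondecreasing and bounded. Multiplying $F$ by a constant, we may assume that
\[
d(x):=1-m/m_p\quad\text{is nonincreasing and tends to }0 .
\]
Let $w(x)=\omega F(\omega)$ and $\mathcal P=\frac43(\partial_x+\frac12)(\partial_x+\frac32)$, so that $1-w=\mathcal Pd$. By the equation, \eqref{eq:scal} and Lemma \ref{lem:weights}, all derivatives of $w$ are bounded. Hence $w(\cdot+n)\to1$ in $\mathcal C^2_{\rm loc}$ as $n\to\infty$. Passing to the limit in the equation gives $\nu-1=\alpha\Lambda_0>0$. Since $d'\le0$ and $\nu-1\le\frac12$, identity \eqref{eq:int} with $\beta=0$ becomes
\begin{equation}\label{eq:d}
1-\frac K{\Lambda_0m_p}=d+\frac{d'}{\nu-1}\le d+2d' .
\end{equation}

By \eqref{eq:K},
\[
\frac K{m_p}(x)=\int_{\R^3}k(y)\,w(x+y_1)w(x+y_2)w(x+y_3)\dd y,
\]
where $k\ge0$ is symmetric and $\int k=\Lambda_0$. With $\zeta$ from Lemma \ref{lem:test}, define
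\[
\Psi[v](x)=3\int_{\R^3}k(y)\,\zeta(x-y_1)\,v(x-y_1+y_2)\,v(x-y_1+y_3)\dd y .
\]
Translate \eqref{eq:d} by $n$ and integrate it against $\zeta$. With $w_{n,t}=1+t(w(\cdot+n)-1)$, we get
\[
\int_\R d(x+n)Z_n(x)\dd x\le0,\qquad Z_n:=\frac1{\Lambda_0}\int_0^1\mathcal P^*\Psi[w_{n,t}]\dd t-\zeta+2\zeta',
\]
where $\mathcal P^*$ is the formal adjoint of $\mathcal P$.

We need two facts about $Z_n$. First, $\mathcal P$ commutes with convolutions and $\mathcal P(K/m_p)=\omega\Q$, so that $\mathcal P^*\Psi[1]=J*\zeta-\LL_*\zeta$. By dominated convergence, $Z_n\to Z_*$ in $L^1(\R)$.

Second, $Z_n\ge0$ to the left of $x_0:=\min\operatorname{supp}\zeta$. Indeed $f=w_{n,t}/\omega$ is convex. By Lemma \ref{lem:left} with $\ell=\omega-1$ and by scaling, the variational derivative of $K(R)$ with respect to $\sqrt Sf(S)$ is a convex function of $S<R$. With $S=e^x$, the function $S^{-1/2}\Psi[w_{n,t}]$ is a positive superposition of these derivatives over $R\ge e^{x_0}$. Finally $\mathcal P^*\Psi=\frac43S^{5/2}\partial_S^2(S^{-1/2}\Psi)$.

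As $d$ is nonnegative and nonincreasing and $Z_*>0$, these facts give
\[
0\ge d(x_0+n)\Big(\int_{-\infty}^{x_0}Z_n-\|Z_n-Z_*\|_{L^1}\Big).
\]
The bracket is positive for large $n$, so $d$ vanishes for large $x$. Then, for large $R$, we have $c=\frac32$ and $K=\Lambda_0m_p$. Hence $(D-1)(D-\frac32)K=0$, which contradicts Proposition \ref{prop:touch}.
\end{proof}

\section{Existence of a self-similar profile}\label{sec:exi}

\subsection{\emph{A priori} estimates}
Let $\Sol$ be the set of triples $(F,\beta,\alpha)\in\X\times(0,\infty)\times[0,\infty)$ such that $F$ is admissible, solves \eqref{eq:hom}, and satisfies
\[
F(0)=1,\qquad c(1)=\tfrac32 .
\]
The exponent is determined by the equation at the origin: $\nu=\alpha\Q(F)(0)\ge0$. The condition $c(1)=\frac32$ can be written
\[
\vartheta(F):=\int_0^1\sqrt\omega\,(3\omega-1)F\dd\omega=0,
\]
since $\vartheta(F)=m(1)(2c(1)-3)$.

\begin{lem}\label{lem:strict}
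If $(F,\beta,\alpha)\in\Sol$, then $\kappa'<0$ on $[0,\infty)$, and $Dc<0$ wherever $c\le2$.
\end{lem}

\begin{proof}
The equation shows that $F\in\mathcal C^3((0,\infty))$, and it reads
\begin{equation}\label{eq:kappa}
\alpha\,\Q(F)/F=\nu-\kappa\omega+\beta\omega\big(\tfrac72-\kappa\omega\big).
\end{equation}
Suppose that $\kappa'(R)=0$. If $R>0$, then $\kappa''(R)=0$ as well, since $\kappa'\le0$. In all cases the second derivative of \eqref{eq:kappa} at $R$ is $-2\beta\kappa<0$. If $R\kappa(R)>1$, applying $\partial^2+R^{-1}\partial$ gives $-\kappa/R+\beta(\frac7{2R}-4\kappa)<0$. This contradicts Proposition \ref{prop:log}.

Suppose now that $c(R)\le2$ and $Dc(R)=0$. By \eqref{eq:int} and \eqref{eq:K},
\[
q:=\alpha K/m=(1+\beta R)(c-1)+\nu-\tfrac32\ge0 .
\]
At $R$ we have $D^2c\ge0$, hence $D^2q\ge Dq=\beta R(c-1)>0$. In particular $\alpha>0$. With $\lambda,\gamma$ as in Proposition \ref{prop:touch},
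\[
\alpha(D-\lambda)(D-\gamma)K=m\big[D^2q+(3-c-\lambda)Dq+(c-\lambda)(3-2c)q\big].
\]
Here $3-c-\lambda\ge-1$ and $(c-\lambda)(3-2c)\ge0$, so the right-hand side is nonnegative. This contradicts Proposition \ref{prop:touch}. Since admissibility gives $Dc\le0$ wherever $c\le2$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:bounds}
On $\Sol$ one has $0\le\nu<\frac32$ and $\beta\le\frac92$. Moreover $\alpha$, $\kappa(0)$ and $\sup_\omega(1+\omega)F$ are bounded uniformly on $\Sol$.
\end{lem}

\begin{proof}
Divide \eqref{eq:int} by $R$ and let $R\to\infty$. By \eqref{eq:mass}, $\beta E(\infty)=(\frac32-\nu)M(\infty)$, so $\nu<\frac32$. Since $E(1)=M(1)/3$, we have $E(\infty)\ge M(\infty)/3$, so $\beta\le\frac92$.

For the rest of the proof we replace $(F,\alpha)$ by $(F/m(1),\alpha\,m(1)^2)$, so that $m(1)=1$. Admissibility gives $m\le R^{3/2}$ for all $R$. Since $m\ge\frac4{15}R^{5/2}F(R)$, we get
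\[
F(\omega)\le\frac{15}{4\omega}.
\]
Also $F(0)\ge\frac{15}4$, because $m(1)\le\frac4{15}F(0)$. It is therefore enough to bound $\alpha$, $F(0)$ and $\kappa(0)$ in this normalization.

As $F$ decreases, $E(\frac12)\le\frac3{10}M(\frac12)$. Then $\vartheta(F)=0$ gives $\frac1{10}M(\frac12)\le F(\frac12)$. Together with $\frac32=M(1)\le M(\frac12)+\frac12F(\frac12)$, this yields $F(\frac12)\ge\frac17$. So $K(\frac14)$ is bounded below by \eqref{eq:K}, and \eqref{eq:int} bounds $\alpha$.

Differentiating \eqref{eq:hom} at the origin gives $(1+\nu)F'(0)+\frac72\beta F(0)=\alpha\Gamma'(0)$. Since $-\Gamma'(0)\le2F(0)\int F^2\lesssim F(0)^2$, we obtain $\kappa(0)\lesssim F(0)$.

Suppose finally that $a_n:=F_n(0)\to\infty$ along a sequence. The functions $a_n^{-1}F_n(\cdot/a_n)$ solve \eqref{eq:hom} with the same $\alpha_n,\nu_n$ and with $\beta_n/a_n$ in place of $\beta_n$. They equal $1$ at the origin, are uniformly Lipschitz, and are bounded by $15/(4\omega)$. Their local exponents are at least $\frac32$ on $(0,a_n)$.

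A subsequence converges locally uniformly to a solution $F$ of $DF+\nu F=\alpha\Q(F)$, with $\nu\le\frac32$, $F(0)=1$ and $c\ge\frac32$ everywhere. The limit is smooth on $(0,\infty)$ by the equation. Being convex and Lipschitz, it is $\mathcal C^1$ up to the origin, so it is admissible. We have $\alpha>0$, since otherwise $F$ would be a pure power. This contradicts Proposition \ref{prop:RJ}.
\end{proof}

\subsection{Continuation}

\begin{prop}\label{prop:cont}
The infimum of $\beta$ over $\Sol$ is zero.
\end{prop}

\begin{proof}
\emph{Fixed point formulation.} For $F\in\X$, $\beta>0$ and $\alpha\ge0$ with $\nu:=\alpha\Q(F)(0)>-1$, set
\begin{gather*}
G=\alpha(1+\beta\omega)^{5/2-\nu}\Q(F),\qquad\Phi(\omega)=1+\int_0^1\theta^{\nu-1}\big(G(\theta\omega)-\nu\big)\dd\theta,\\
\mathcal T(F,\beta,\alpha)=(1+\beta\omega)^{\nu-7/2}\,\Phi .
\end{gather*}
Then $\Phi$ is the only $\mathcal C^1$ solution of $(D+\nu)\Phi=G$ with $\Phi(0)=1$. So $F=\mathcal T(F,\beta,\alpha)$ is equivalent to \eqref{eq:hom} with $F(0)=1$. Moreover
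\begin{equation}\label{eq:tail}
\omega^\nu\Phi(\omega)=\Phi(1)+\int_1^\omega y^{\nu-1}G\dd y,\qquad\Phi''(\omega)=\int_0^1\theta^{\nu+1}G''(\theta\omega)\dd\theta,
\end{equation}
and $y^{\nu-1}G=O(y^{-3/2})$. Thus, locally uniformly in $(F,\beta,\alpha)$, the $k$-th derivative of $\mathcal T$ is $O(\omega^{-7/2-k})$ for $k\le2$. The second derivatives are equicontinuous, at the origin by Lemma \ref{lem:origin} and elsewhere by the equation for $\Phi$. Hence $\mathcal T$ is continuous and locally compact with values in $\X$.

We shall apply Theorem \ref{theo:LS} in $\X\times\R$ to
\[
\mathcal F(F,\beta,\alpha)=\big(\mathcal T(F,\beta,\alpha),\ \beta-\vartheta(F)\big).
\]
For $\alpha=0$ we have $\mathcal T=(1+\beta\omega)^{-7/2}$, independently of $F$. By \eqref{eq:int} its local exponent is $1+\frac3{2(1+\beta R)}$. So this function is admissible, and $\beta\mapsto\vartheta(\mathcal T)$ has exactly one zero, $\beta=2$, which is simple. Therefore the section of $\Sol$ at $\alpha=0$ is a single fixed point, of index $\pm1$.

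Assume that $\beta\ge\beta_0>0$ on $\Sol$. We show that $\Sol$ is then compact and relatively open in the set of fixed points, which contradicts Theorem \ref{theo:LS}.

\smallskip
\emph{Compactness.} If $F\lesssim(1+\omega)^{-s}$ with $s\in\{1,2\}$, then Lemma \ref{lem:weights} and \eqref{eq:tail} give $F\lesssim(1+\omega)^{-s-1}$. By Lemma \ref{lem:bounds}, $F\lesssim(1+\omega)^{-3}$ uniformly on $\Sol$. By \eqref{eq:hom} and \eqref{eq:scal}, the same bound holds for $DF$ and $D^2F$.

Next, $|F'|\le\kappa(0)$. Lemma \ref{lem:origin} and \eqref{eq:tail} give $\sup_{[0,\omega]}F''\lesssim1+\omega\sup_{[0,1]}F''$ for $\omega\le1$. Taking $\omega$ small and using the bound on $D^2F$ in $[\omega,1]$, we see that $F''$ is bounded.

Thus $\Sol$ is bounded, and it is precompact by the above bounds on $\mathcal T$. It is closed, since positivity of limits follows from $F\ge e^{-\kappa(0)\omega}$.

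\smallskip
\emph{Openness.} Let $(F_n,\beta_n,\alpha_n)$ be fixed points converging to $(F,\beta,\alpha)\in\Sol$. By \eqref{eq:tail}, $\omega^{7/2}F_n$ has a limit at infinity, uniformly in $n$. These limits converge to the corresponding limit for $F$. The latter is positive, because
\[
D\log(\omega^\nu\Phi)\ge-\frac{\alpha\LL(F)}{1+\beta\omega}
\]
and $\LL(F)$ is bounded. Hence $F_n\gtrsim(1+\omega)^{-7/2}$ for large $n$.

Since $\Q(F_n)$ is bounded in $\X$, \eqref{eq:kappa} gives $\omega\kappa_n=\frac72+O(\omega^{-1/2})$ and $D(\omega\kappa_n)=O(\omega^{-1/2})$. So $\kappa_n'<0$ on a half-line independent of $n$. On such a half-line we also have $Dc_n=(R^{5/2}F_n-c_nE_n)/m_n<0$.

On bounded intervals, $\kappa_n'\to\kappa'$ and $c_n\to c$ uniformly, and $Dc_n\to Dc$ uniformly away from $0$. By Lemma \ref{lem:strict}, for large $n$ we have $\kappa_n'<0$ everywhere and $Dc_n<0$ wherever $c_n\le2$. So $F_n$ is admissible and $(F_n,\beta_n,\alpha_n)\in\Sol$.
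\end{proof}

\subsection{Proof of Theorem \ref{theo:main}}
Take $(F_n,\beta_n,\alpha_n)\in\Sol$ with $\beta_n\to0$. By Lemma \ref{lem:bounds}, and as at the end of its proof, a subsequence converges to an admissible solution of
\[
DF+\nu F=\alpha\Q(F),\qquad F(0)=1,\quad\alpha>0,\quad\nu\le\tfrac32 .
\]
By Proposition \ref{prop:RJ} and admissibility, there is $\delta\in(0,\frac18]$ such that $c\le\frac32-\delta$ for large $R$. Hence $m\lesssim R^{3/2-\delta}$ at infinity, and $F\lesssim(1+\omega)^{-1-\delta}$. Since $K\ge0$, \eqref{eq:int} gives $c\ge\frac52-\nu$, so that $\nu>1$.

The equation can be written
\[
\omega^\nu F(\omega)=\alpha\int_0^\omega y^{\nu-1}\Q(F)\dd y .
\]
By Lemma \ref{lem:weights}, a bound $F\lesssim(1+\omega)^{-s}$ improves to $F\lesssim(1+\omega)^{-\min(s+\delta,\nu)}$. After finitely many steps $F\lesssim(1+\omega)^{-\nu}$. The integral then converges at infinity, and $\omega^\nu F$ has a finite limit $F_\infty$. This limit is positive, because $D\log(\omega^\nu F)\ge-\alpha\LL(F)$ and $\LL(F)\lesssim\omega^{-2\delta}$.

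If $\nu$ were equal to $\frac32$, then \eqref{eq:int} and \eqref{eq:mass} would give $E=\alpha K=o(R)$, whereas $E\sim F_\infty R$. So $\nu<\frac32$. The function $\sqrt{\alpha\mu}\,F$ solves \eqref{eq:profile} and has all the required properties.\qed

\subsection{Proof of Theorem \ref{theo:finite}}
Let $\Y$ be the space of continuous functions $v$ on $[0,\infty)$ such that $(1+\xi)^sv\to0$ at infinity, with the weighted supremum norm. By Lemma \ref{lem:weights}, $\Q$ is a continuous cubic map on $\Y$. Put
\[
f(t,\omega)=(1-t)^{-\nu\mu}(F+v)(\tau,\xi),\qquad\tau=-\log(1-t),\quad\xi=\omega(1-t)^{-\mu}.
\]
Then \eqref{eq:1} becomes $\partial_\tau v=\mathbf Lv+\mathbf N(v)$. Here $\mathbf N$ is a sum of continuous quadratic and cubic terms, and
\[
\mathbf Lv=-\mu(D+\nu)v-\LL(F)v+\int_0^\infty\J(\cdot,S)v(S)\dd S .
\]

Since $\LL(F)\ge0$, the first two terms generate a strongly continuous semigroup of norm at most $e^{-\mu(\nu-s)\tau}$. The integral operator is compact. Indeed, by Lemma \ref{lem:weights} it maps the unit ball into functions that are $O(\xi^{2-3s})$. These functions are equicontinuous, because $\J$ is bounded, continuous off the diagonal, and $s>1$.

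A compact perturbation of the generator does not change the essential growth bound. To the right of any vertical line beyond that bound, the spectrum consists of finitely many eigenvalues of finite multiplicity; see \cite[Sections IV.2 and V.3]{EN}. So there are $\varepsilon>0$ and an invariant splitting $\Y=\Y_-\oplus\Y_+$, with projections $P_\pm$, with the following properties. The semigroup has growth bound less than $-\varepsilon$ on $\Y_-$. The space $\Y_+$ is finite dimensional, and the eigenvalues of $\mathbf L$ on it have real part greater than $-\varepsilon$.

For small $v_-\in\Y_-$, the Lyapunov--Perron equation
\[
v(\tau)=e^{\tau\mathbf L}v_-+\int_0^\tau e^{(\tau-\tau')\mathbf L}P_-\mathbf N(v)\dd\tau'-\int_\tau^\infty e^{(\tau-\tau')\mathbf L}P_+\mathbf N(v)\dd\tau'
\]
is solved by contraction in the norm $\sup_\tau e^{\varepsilon\tau}\|v\|_\Y$. Set $\Theta(v_-)=P_+v(0)$. Then $\Theta(0)=0$, and the Lipschitz constant of $\Theta$ is arbitrarily small near $0$. Every small $v_0$ with $P_+v_0=\Theta(P_-v_0)$ generates a solution which is $O(e^{-\varepsilon\tau})$.

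By density, there is a space $\Y_c$ of compactly supported functions which $P_+$ maps isomorphically onto $\Y_+$. Let $\chi_n$ be a continuous, compactly supported cutoff with values in $[0,1]$, equal to $1$ on $[0,n]$. As $s<\nu$, we have $(\chi_n-1)F\to0$ in $\Y$. A second contraction gives $z_n\in\Y_c$, with $z_n\to0$, such that $v_0=(\chi_n-1)F+z_n$ satisfies $P_+v_0=\Theta(P_-v_0)$. For large $n$, the datum $\chi_nF+z_n$ is nonnegative and compactly supported.

The corresponding $f$ solves \eqref{eq:1}, an ordinary differential equation in $\Y$, on $[0,1)$, and it satisfies the stated estimate. It is nonnegative because $\Q=\Q^+-f\LL$. By Lemma \ref{lem:weights} and Gronwall's lemma, it decays faster than any power of $\omega$, locally uniformly in $t<1$. Mass and energy are therefore conserved.\qed

\section{Conclusion and perspectives}
We have shown that the nonlinear eigenvalue problem \eqref{eq:profile} has a solution, and that the resulting profile occurs in the blow-up of solutions with finite mass and energy. Several questions remain open.

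\subsection{The exponent}
We only prove that $1<\nu<\frac32$. The computations in \cite{ST,LLPR,SGMN} suggest that $\nu$ is unique and larger than the Kolmogorov--Zakharov exponent $\frac76$. Our argument gives neither property.

\subsection{Stability}
Theorem \ref{theo:finite} rests on stability up to finitely many directions. Simulations indicate that the only non-decaying modes are those generated by the symmetries of \eqref{eq:1}. A proof would require more information on the eigenvalues of $\mathbf L$.

\subsection{The Nordheim equation}
In the variables \eqref{eq:ansatz}, the quadratic terms of the Nordheim equation are formally of lower order. We expect Theorem \ref{theo:finite} to extend to that equation, with the same profile. Since those terms are unbounded on $\Y$, the extension needs an additional argument.

\appendix
\section{Contribution of the high frequencies}\label{app}

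Throughout this appendix $\ell=1+c_0(\omega-1)$ with $\frac32<c_0\le2$, and $f(1)=1$. Since $c\ge c_0$ on $(0,1)$, with equality at $1$,
\begin{equation}\label{eq:P}
\begin{gathered}
\int_0^1\ell\sqrt\omega f\dd\omega=0,\\
P(u):=\int_0^{1-u}\ell(z+u)\sqrt zf(z)\dd z=(M-c_0m)(1-u)\ge uM(1-u).
\end{gathered}
\end{equation}
For a nonincreasing function $\varphi$ we set
\[
\Xi_\varphi(u)=\int_0^1\ell\sqrt\omega\,\varphi(\omega+u)\dd\omega,\qquad b_\varphi(u)=\int_u^1\ell(\omega)\sqrt{\omega-u}\,\big(\varphi(\omega-u)-\varphi(\omega)\big)\dd\omega,
\]
with $b_\varphi=0$ for $u\ge1$. By \eqref{eq:Jright},
\begin{equation}\label{eq:U}
U(S)=\int_0^1\ell\sqrt\omega\,B(\omega,S)\dd\omega+2\int_0^1\big(f(S+u)+f(S-u)\big)b_f(u)\dd u .
\end{equation}

We say that a function on $(0,1)$ has \emph{nonnegative tails} if its integral over every interval $(v,1)$ is nonnegative. Its integral against any nonnegative nondecreasing weight is then nonnegative. Since $c_0\le2$, we have $\int_\omega^1\ell\ge\omega(1-\omega)$, so $\ell$ has nonnegative tails. The same holds for $b_\varphi$, because
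\begin{equation}\label{eq:btail}
\int_v^1b_\varphi=\int_v^1\ell(\omega)\int_0^{\omega-v}\sqrt z\,\big(\varphi(z)-\varphi(\omega)\big)\dd z\dd\omega
\end{equation}
and the inner integral is nondecreasing in $\omega$.

\begin{proof}[Proof of Lemma \ref{lem:right}]
Let $\sigma=\frac52-c_0\in(\frac12,1)$, $S>1$ and $\tau=\frac3{2S}$. We must show that $j:=\tau U(S)-U'(S)\ge0$. Write $\varrho_\varphi=\tau\varphi-\varphi'$. By \eqref{eq:U},
\begin{multline}\label{eq:j}
j=\int_0^1\ell\sqrt\omega\,(\tau-\partial_S)C(\omega,S)\dd\omega\\
+2\int_0^\infty\varrho_f(S+u)(\Xi_f+b_f)\dd u+2\int_0^1\varrho_f(S-u)\,b_f\dd u .
\end{multline}

\emph{Step 1: $\Xi_f+b_f\ge0$.} By log-convexity, $\Delta(z)=1-f(z+u)/f(z)$ is nonnegative and nonincreasing. By \eqref{eq:P},
\[
\Xi_f+b_f=\int_0^1\mathsf t\,\Delta\sqrt zf\dd z,
\]
where $\mathsf t=c_0u$ for $z<1-u$ and $\mathsf t=-\ell(z)$ for $z>1-u$. The function $\mathsf t$ changes sign once, from positive to negative. Moreover $\int_0^1\mathsf t\sqrt zf$ equals $P(u)\ge0$ if $u<1$, and $0$ if $u\ge1$. The claim follows. We may therefore bound $j$ from below by replacing $\varrho_f(S+u)$ with $\tau f(S+u)$ in \eqref{eq:j}.

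\smallskip
\emph{Step 2: reduction to an exponential on $(0,1)$.} Let $\ee=e^{\sigma(1-\omega)}$. Write $f=h+\rho$, where $h=\ee$ on $[0,1]$ and $h=f$ on $[1,\infty)$. Then $h$ is log-convex with $|h'|\le\sigma h$. The function $\rho$ is convex, nonincreasing and supported in $[0,1]$, so it is a positive superposition of functions $(Y-\cdot)_+$ with $Y\le1$.

Let $A_h,C_h$ denote $A,C$ computed with $h$. Then $C(\omega,S)=C_h(\omega,S)+\int\rho(\omega+u)(h+f)(S-u)\dd u$. The terms of our lower bound which contain $\Xi_\rho$ or $b_\rho$ are
\[
\int_0^1(\Xi_\rho+b_\rho)\big[2\tau h(S+u)+(2\varrho_h+\varrho_\rho)(S-u)\big]\dd u+\int_0^1b_\rho\,\varrho_\rho(S-u)\dd u .
\]
Both weights are nonnegative and nondecreasing in $u$, by convexity. So these terms are nonnegative if $\Xi_\rho+b_\rho$ has nonnegative tails. Now
\[
(\Xi_\rho+b_\rho)(u)=\int_0^{1-u}\sqrt z\,\big[\ell(z+u)\rho(z)-c_0u\,\rho(z+u)\big]\dd z .
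\]
For $\rho=(Y-\cdot)_+$ and $a=(Y-v)_+$, its integral over $(v,1)$ is at least
\[
\int_0^a\sqrt z\,(a-z)^2(z+v)\dd z-2\int_0^a(a-z)\big(\tfrac4{15}z^{5/2}+\tfrac23vz^{3/2}\big)\dd z=\tfrac{16}{945}\,a^{9/2}\ge0 .
\]
We are left with
\begin{equation}\label{eq:j2}
j\ge\int_0^1\ell\sqrt\omega\,y\dd\omega+2\int_0^1\big(\tau f(S+u)+\varrho_f(S-u)\big)b_h\dd u,
\end{equation}
where $y(\omega):=(\tau-\partial_S)C_h(\omega,S)+2\tau A_h(\omega,S)$.

\smallskip
\emph{Step 3: two constants.} Let $N(\omega)=-\int_0^\omega\ell\sqrt z\,\ee\dd z$, $\xi=-N(1)$ and $\eta=\int_0^1N_+$. We claim that
\begin{equation}\label{eq:const}
\xi\ge\sigma/5,\qquad\eta\le1/12 .
\end{equation}
We have $\partial_\sigma(\ell\ee)=(1-z)(1+\ell)\ee\ge2z(1-z)$. So $\eta$ is nonincreasing in $\sigma$, and $\partial_\sigma\xi\ge\frac8{35}>\frac15$. It is thus enough to treat $\sigma=\frac12$, where $\ell=2z-1$.

The numbers $I_k=\int_0^1\sqrt z\,(2z-1)(1-z)^k\dd z$ satisfy $I_0=\frac2{15}$, $I_1=-\frac4{105}$ and $I_2=-\frac{16}{315}$, with $I_2\le I_k<0$ for all $k\ge1$. Expanding the exponential, we find
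\begin{gather*}
\tfrac1{10}<\tfrac2{15}-\tfrac{16}{315}(\sqrt e-1)\le\xi\le I_0+\tfrac12I_1+\tfrac18I_2<0.108,\\
\int_0^1N\le\tfrac4{105}+\tfrac{16}{315}(\sqrt e-1)<0.0711 .
\end{gather*}
The function $N$ first increases and then decreases. On $[1-2\xi,1]\subset[0.784,1]$ we have $-N'\ge(2z-1)\sqrt z\ge\frac12$. Hence $\int N_-\le\xi^2<0.0117$, and $\eta<0.0828$. This proves \eqref{eq:const}.

\smallskip
\emph{Step 4: conclusion.} Since $\xi\ge0$ and $\sqrt{(1-u/\omega)_+}$ is nondecreasing in $\omega$,
\[
b_h(u)=(e^{\sigma u}-1)\int_u^1\ell\sqrt{\omega-u}\;\ee\dd\omega\ge0 .
\]
Integrating \eqref{eq:btail} by parts gives $\int_0^1b_h\ge\frac23\sigma\int_0^1\omega^{5/2}(1-\omega)\dd\omega=\frac{8\sigma}{189}$. By convexity of $f$, the last term of \eqref{eq:j2} is at least $4\tau f(S)\int b_h\ge\tau f(S)/12$.

Let $\bar h=h(\frac{S+\omega}2)$. Then $y=\Omega-\bar h^2$, where
\[
\Omega=2\int_0^{(S-\omega)/2}h(\omega+u)\varrho_h(S-u)\dd u+2\tau\int_0^\infty h(\omega+u)h(S+u)\dd u .
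\]
Log-convexity gives $\Omega\ge\tau(S-\omega+1/\sigma)\bar h^2\ge\frac32\bar h^2$. Differentiation in $\omega$ gives $y'\ge-\sigma\Omega-\tau\bar h^2$. Thus
\[
y\ge\tfrac12\bar h^2,\qquad(y/\ee)'\ge-(\sigma+\tau)\,\bar h^2/\ee .
\]
The function $\bar h^2/\ee$ is nondecreasing in $\omega$, and at $\omega=1$ it is at most $h(1)h(S)=f(S)$. Let $\omega_*$ be the zero of $N$ in $(0,1)$, and let $a_*\le f(S)$ be the value of $\bar h^2/\ee$ there. Since $\ell>0$ on $(\omega_*,1)$,
\begin{align*}
\int_0^1\ell\sqrt\omega\,y\dd\omega&=\int_0^{\omega_*}N\,(y/\ee)'\dd\omega+\int_{\omega_*}^1\ell\sqrt\omega\,y\dd\omega\\
&\ge a_*\big(\tfrac12\xi-(\sigma+\tau)\eta\big)\ge-\tau f(S)/12,
\end{align*}
by \eqref{eq:const}. Hence $j\ge0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:two}]
Here $\ell=2\omega-1$, $M(1)=1$, $m(1)=E(1)=\frac12$, and $m(r)\le r^2/2$ on $[0,1]$. Two integrations by parts show that
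\begin{equation}\label{eq:cvx}
\int_0^1\varphi\sqrt\omega f\dd\omega\le\int_0^1\varphi\dd\omega\qquad\text{for every smooth convex }\varphi .
\end{equation}
On $[1,\infty)$ we have $\kappa\le\frac12$. Set $d=(S\kappa-\frac12)f\,\mathbf 1_{S>1}$. We must prove that $\int Ud>0$.

The integral $\int B(\omega,S)d(S)\dd S$ is the derivative of
\[
\Gamma(\omega)=\iint_{x,y>\omega}f(x)f(y)f(z)\dd x\dd y,\qquad z=x+y-\omega,
\]
in the direction $d$. We split it according to whether both, one or neither of $x,y$ exceeds $1$. In the first region we write the integrand as
\[
-(x\partial_x+y\partial_y+\tfrac32)\big(f(x)f(y)f(z)\big)-\omega f(x)f(y)|f'(z)|
\]
and integrate by parts. In the second we use
\[
V(u):=\int_1^\infty\big[d(y)f(y+u)+f(y)d(y+u)\big]\dd y=f(1+u)+u\int_1^\infty f(y)|f'(y+u)|\dd y .
\]
Then \eqref{eq:U} gives $\int Ud=T_1+T_2+T_3+T_4$, where
\begin{align*}
T_1&=\int_0^1\ell\sqrt\omega\,\big(2A_1+\tfrac12\Gamma_1-\omega\Gamma_1'\big)\dd\omega,&
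T_2&=2\int_0^1\big(P-2uG\big)V\dd u,\\
T_3&=2\int_1^2d(S)\int_{S-1}^1f(S-u)\,b_f(u)\dd u\dd S,&
T_4&=\int_1^2d(S)\int_0^1\ell\sqrt\omega\,\Pi(S+\omega)\dd\omega\dd S .
\end{align*}
Here
\begin{gather*}
A_1(\omega)=\int_1^\infty f(x)f(x+1-\omega)\dd x,\qquad\Gamma_1(\omega)=\iint_{x,y>1}f(x)f(y)f(z)\dd x\dd y,\\
G(u)=\int_0^{1-u}\sqrt z\,f(z+u)\dd z,\qquad\Pi=(f\mathbf 1_{[0,1]})*(f\mathbf 1_{[0,1]}).
\end{gather*}
Let $k=2\kappa(2)\in(0,1]$.

\smallskip
\emph{The term $T_1$.} Both $A_1$ and $\Gamma_1$ are nondecreasing, and $\int_0^1\ell\sqrt\omega\,\varphi\ge\frac2{15}\varphi(\frac12)$ for nondecreasing $\varphi$. Since $\kappa(z)\le\frac12$, we have $\Gamma_1'\le\frac12\Gamma_1$. Since $\kappa(z)\le\kappa(x)$, we also have
\[
\Gamma_1'\le\iint_{x,y>1}|f'(x)|f(y)f(z)\dd x\dd y=A_1-\Gamma_1',
\]
that is, $\Gamma_1'\le\frac12A_1$. For every $\omega'\in[\frac12,1]$,
\[
\frac12\int_0^1\ell\sqrt\omega\,\Gamma_1\dd\omega\ge\tfrac1{15}\Gamma_1(\tfrac12)\ge\tfrac2{15}e^{-1/4}\,\Gamma_1'(\omega')\ge\tfrac1{10}\Gamma_1'(\omega').
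\]
As $\int_{1/2}^1\ell\omega^{3/2}=\frac6{35}+\frac4{35}2^{-5/2}<\frac15$, this term absorbs half of $\int_{1/2}^1\ell\omega^{3/2}\Gamma_1'$. Therefore
\[
T_1\ge\int_0^1\ell\sqrt\omega\,\big(2-\tfrac14\omega\mathbf 1_{\omega>1/2}\big)A_1\dd\omega\ge\big(\tfrac4{15}-\tfrac1{20}\big)A_1(\tfrac12).
\]
Moreover $A_1(\frac12)\ge e^{-1/4}\int_1^\infty f^2\ge e^{-1/4}\big(1-e^{-1}+e^{-1}/k\big)$. Since $\frac{13}{60}e^{-1/4}>\frac16$ and $e<3$,
\[
T_1\ge\frac16+\frac{1-k}{18k}.
\]

\emph{The term $T_2$.} Clearly $V\le1+u/2$. For $0\le u\le1$ we have $e^{-u/2}\ge1-\frac u2+\frac{u^2}{10}$ and $e^{-u}\ge1-u+\frac{u^2}3$, so that
\[
V\ge e^{-u/2}+\tfrac u2e^{-u}\ge1-\tfrac25u^2+\tfrac16u^3\ge1-\tfrac u4 .
\]
By \eqref{eq:P}, $P\ge uG$. Writing $P-2uG=(P-uG)-uG$, we get
\[
T_2\ge2\int_0^1P\,(1-\tfrac u4)\dd u-\int_0^1\big(4u+\tfrac12u^2\big)G\dd u .
\]
Now $\int_0^1P(1-\frac u4)\dd u=\frac12-\int_0^1m(r)(\frac74+\frac r2)\dd r\ge\frac7{48}$. By \eqref{eq:cvx},
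\[
\int_0^1uG=\frac4{15}\int_0^1x^{5/2}f\le\frac4{45},\qquad\int_0^1u^2G=\frac{16}{105}\int_0^1x^{7/2}f\le\frac4{105}.
\]
Hence $T_2\ge\frac7{24}-\frac{16}{45}-\frac2{105}=-\frac{209}{2520}>-\frac1{12}$.

\smallskip
\emph{The term $T_3$.} The inner integral is nonnegative, because $b_f$ has nonnegative tails. On $(1,2)$ we have $d\ge-\frac12(1-k)$. So
\[
T_3\ge-(1-k)\int_0^1f(r)\Big(\int_{1-r}^1b_f\Big)\dd r .
\]
In \eqref{eq:btail} we use $f(\omega)\ge1$, together with either $\ell\le1$, or $\int_0^1\sqrt z\,(f-1)=\frac13$ and $\int_0^1\ell_+=\frac14$. This gives
\[
\int_{1-r}^1b_f\le\min\Big(\frac{r^2}2-\frac4{15}r^{5/2},\ \frac1{12}\Big)\le\frac{\sqrt r}8,
\]
where the first bound is used for $r\le\frac49$ and the second for $r\ge\frac49$. Thus $T_3\ge-\frac18(1-k)$, and
\[
T_1+T_3\ge\frac16-\Big(\frac1{\sqrt8}-\frac1{\sqrt{18}}\Big)^2=\frac16-\frac1{72}.
\]

\emph{The term $T_4$.} On $(1,2)$ we have $\Pi'(\Sigma)=-f(\Sigma-1)-\int_{\Sigma-1}^1f(x)|f'(\Sigma-x)|\dd x$, which is negative and nondecreasing. Also $\Pi=0$ on $[2,\infty)$. So $\omega\mapsto\Pi(S+\omega)$ is a positive superposition of functions $(Y-\omega)_+$ with $Y\le1$. For these,
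\[
\int_0^1\ell\sqrt\omega\,(Y-\omega)_+\dd\omega=-\tfrac4{15}Y^{5/2}\big(1-\tfrac67Y\big)\in\big[-\tfrac Y{16},0\big],
\]
the ratio to $Y$ being extremal at $Y=\frac7{10}$. The inner integral in $T_4$ therefore lies in $[-\Pi(S)/16,0]$. Since $d\le\frac12(S-1)$, and $x+y-1\le xy$ on $[0,1]^2$,
\[
T_4\ge-\frac1{32}\Big(\int_0^1xf\dd x\Big)^2\ge-\frac{M(1)E(1)}{32}=-\frac1{64}.
\]

Altogether, $\int Ud\ge\frac16-\frac1{72}-\frac1{12}-\frac1{64}>0$.
\end{proof}

\end{document}
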